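\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{propo}[thm]{PROPOSITION}
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{rmq}{Remark}[section]
\numberwithin{equation}{section}
\def\rn{{\mathbb R^n}}
\def\eps{\varepsilon}
\def\KK{\mathcal K}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dist}{dist}

\title{A sharp inequality for superharmonic functions, Liouville theorems and a priori estimates for nonvariational, noncooperative elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Gidas--Spruck Liouville theorem to systems $-\Delta u_i=F_i(u)>0$ with any number of components, assuming no cooperativity, no variational structure and no homogeneity. If $|\partial\log F_i/\partial\log u_j|\le p_{ij}$ and the matrix $(p_{ij})$ has spectral radius less than $(n+2)/(n-2)$, then there is no positive solution in $\rn$. This constant is optimal. The proof rests on a new sharp inequality between the moduli of continuity of $\log u$ and $\log(-\Delta u)$, for an arbitrary positive superharmonic function $u$. We also obtain proportionality of the components in the critical case, universal Harnack estimates, a variant for sign-changing nonlinearities, and a priori bounds and existence in bounded domains.
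\end{abstract}

\section{Introduction}

We study positive classical solutions $u=(u_1,\dots,u_m)$ of systems
\begin{equation}\label{syst}
-\Delta u_i=F_i(x,u),\qquad i=1,\dots,m,
\end{equation}
in domains of $\rn$. Throughout, $n\ge3$ and
$$p_S=\frac{n+2}{n-2},\qquad U(x)=(1+|x|^2)^{-(n-2)/2}.$$
The equation $-\Delta u=u^p$ has no positive entire solution if $p<p_S$ \cite{GS2}, and for $p=p_S$ its positive solutions are translates and dilates of a multiple of $U$ \cite{CGS}. We look for a condition which plays the role of $p<p_S$ when \eqref{syst} has neither a comparison principle nor an energy.

\subsection{A model case}

Let $Q=(q_{ij})$ be an arbitrary real $m\times m$ matrix, and consider the Emden--Fowler system
\begin{equation}\label{model}
-\Delta u_i=\prod_{j=1}^m u_j^{q_{ij}},\qquad i=1,\dots,m.
\end{equation}
It is variational only for special $Q$, and it is noncooperative as soon as an off-diagonal exponent is negative. We write $|Q|=(|q_{ij}|)$ and denote the spectral radius by $\rho$.

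\begin{thm}\label{illus1}
(i) If $\rho(|Q|)<p_S$, then \eqref{model} has no positive solution in $\rn$.

(ii) Let $|Q|$ be irreducible and $\rho(|Q|)=p_S$. Then \eqref{model} has a positive solution in $\rn$ if and only if all $q_{ij}\ge0$ and each row of $Q$ has sum $p_S$. In that case all components of a solution are multiples of one function $U((x-x_0)/\lambda)$.
\end{thm}

Nothing is assumed about the solutions at infinity. In a smooth bounded domain $\Omega$ we consider
\begin{equation}\label{bvp}
-\Delta u_i=a_i(x)\prod_{j=1}^m u_j^{q_{ij}}+\mu_i(x)u_i,\qquad i=1,\dots,m,
\end{equation}
in one of the following two situations:
\begin{itemize}
\item[(D)] $u=0$ on $\partial\Omega$, and all $q_{ij}\ge0$;
\item[(N)] $\partial_\nu u=0$ on $\partial\Omega$, the $q_{ij}$ have arbitrary signs, and positive means positive in $\overline\Omega$.
\end{itemize}
Let $\lambda_1$ be the first eigenvalue of $-\Delta$ with the corresponding boundary condition. In case (D) let $\psi$ solve $-\Delta\psi=1$ in $\Omega$, $\psi=0$ on $\partial\Omega$. In case (N) let $\psi\equiv1$.

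\begin{thm}\label{illus2}
Let $a_i,\mu_i$ be H\"older continuous, with $a_i>0$ and $\mu_i<\lambda_1$ in $\overline\Omega$. Assume
$$\rho(|Q|)<p_S,\qquad \det(I-Q)\ne0 .$$
Then, in both cases (D) and (N), problem \eqref{bvp} has a positive classical solution. Moreover, there is $C>0$ such that all such solutions satisfy $C^{-1}\psi\le u_i\le C\psi$ in $\Omega$.
\end{thm}

\subsection{Earlier work and outline of the method}

Liouville theorems for systems which reach the Sobolev exponent have mostly relied on one of three structures; see the survey in \cite{QS}.

The first is a Pohozaev identity. For the Lane--Emden system $-\Delta u=v^p$, $-\Delta v=u^q$, it gave the optimal result for $n\le4$ (see \cite{Sou}) and recently in all dimensions \cite{OAI}, see also \cite{Mit}. This requires a variational structure. Without it, even radial solutions of \eqref{model} with $m=2$ are delicate \cite{BVG}.

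The second is cooperativity, which permits moving planes or spheres. For power nonlinearities, these methods typically require that each equation have degree at most $p_S$ \cite{dFF,RZ,Zou}, or that all the scaling exponents $\alpha_i$, given by $\sum_jq_{ij}\alpha_j=\alpha_i+2$, be at least $(n-2)/2$ \cite{BM}. Either condition implies $\rho(Q)\le p_S$, since it provides a positive vector $\xi$ with $Q\xi\le p_S\xi$.

The third was studied systematically by Montaru, Sirakov and Souplet \cite{MSS}, whose work is our starting point. They pointed out that many systems of interest lack both of the previous structures. For two equations they used a sign condition on $F_1-KF_2$, which leads to $u_1\equiv Ku_2$ and thus to a scalar equation. Outside these classes one mostly depends on results for elliptic inequalities, such as those in \cite{AS}, which for a single equation stop at $n/(n-2)$.

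\smallskip
Our approach is to treat each equation separately, by an inequality which does not involve the nonlinearity. For $w:\rn\to\mathbb R$, set
\begin{equation}\label{semi}
[w]=\inf\Bigl\{\|g\|_{L^{n+1}(0,\infty)}\ :\ g\ge0,\ \ |w(x)-w(y)|\le\int_0^{|x-y|}g\ \mbox{ for all }x,y\Bigr\}.
\end{equation}
This is a seminorm, possibly infinite, which vanishes only on constants. We prove that
\begin{equation}\label{key}
[\log(-\Delta u)]\ \ge\ \frac{n+2}{n-2}\,[\log u]
\end{equation}
whenever $u>0$ and $-\Delta u>0$ in $\rn$. For a solution of \eqref{model}, the triangle inequality gives $p_S[\log u_i]\le\sum_j|q_{ij}|\,[\log u_j]$. If these numbers are finite, which can be arranged by rescaling, then $\rho(|Q|)\ge p_S$. The signs of the exponents play no role, because $[-w]=[w]$.

The proof of \eqref{key} has two parts. A maximum principle for functions of two points gives an ordinary differential inequality for the modulus of continuity of $\log u$. We then integrate this inequality, using an identity which is exact for $U$.

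The two-point technique is classical \cite{IL,AC}. The modulus of continuity is viewed as a viscosity subsolution in \cite{Li}, and different weights at the two points are used, for instance, in \cite{AX}. The extremal modulus $(n-2)\arsinh(s/2)$ encodes the comparison of a function with its Kelvin transforms, as in the method of moving spheres \cite{LZ}. To our knowledge, inequality \eqref{key} and the resulting spectral criterion are new.

\subsection{Some systems to which the results apply}

For two equations, $-\Delta u=u^sv^p$ and $-\Delta v=u^qv^t$, with exponents of any sign, Theorem~\ref{illus1} excludes positive entire solutions whenever
$$|s|,|t|<p_S,\qquad |pq|<(p_S-|s|)(p_S-|t|).$$
The case $p<0<q$ describes an activator and an inhibitor, as in the Gierer--Meinhardt model.

For the cyclic system $-\Delta u_i=u_{i+1}^{p_i}$, $u_{m+1}=u_1$, the condition is $|p_1\cdots p_m|<p_S^m$. An example is $n=3$, $(p_1,p_2,p_3)=(4,5,6)$. Here one equation is supercritical and the scaling exponents are $(50,72,62)/119$. So neither of the conditions for moving spheres holds, and neither does the condition $\max\alpha_i\ge n-2$ for inequalities.

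Finally, we return to the system studied in \cite{MSS},
\begin{equation}\label{mss}
-\Delta u=u^rv^p[av^q-cu^q],\qquad -\Delta v=v^ru^p[bu^q-dv^q],
\end{equation}
which contains models of symbiosis, of Bose--Einstein condensates and of chemical reactions. The Liouville theorem \cite[Theorem 2.2]{MSS} assumes $q\ge|p-r|$, a hypothesis whose necessity is left open there. In some cases it also assumes that the solution is bounded. Both restrictions can be removed.

\begin{cor}\label{cormss}
Let $a,b,q>0$, $c,d,p,r\ge0$, $ab>cd$ and $p+q+r<p_S$. Then \eqref{mss} has no positive solution in $\rn$.
\end{cor}

\section{Main results}

\subsection{The inequality}

\begin{thm}\label{thmineq}
If $u\in C^2(\rn)$, $u>0$ and $-\Delta u>0$, then \eqref{key} holds. The constant is optimal: for $u=U$ the two sides are finite, positive and equal.
\end{thm}

\subsection{Liouville and classification results in the whole space}

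Let $P=(p_{ij})$ be a matrix with nonnegative entries. Our only structural hypothesis on $F:(0,\infty)^m\to(0,\infty)^m$ is
\begin{equation}\label{H}
\Bigl|\log\frac{F_i(u)}{F_i(v)}\Bigr|\le\sum_{j=1}^mp_{ij}\Bigl|\log\frac{u_j}{v_j}\Bigr|\qquad\mbox{for all $u,v\in(0,\infty)^m$ and all $i$.}
\end{equation}
For $F\in C^1$ it means $u_j|\partial_jF_i|\le p_{ij}F_i$.

\begin{thm}\label{thmliouv}
Assume \eqref{H} and $\rho(P)<p_S$. Then $-\Delta u=F(u)$ has no positive solution in $\rn$.
\end{thm}

At the threshold, the components become proportional.

\begin{thm}\label{thmcrit}
Assume \eqref{H}, with $P$ irreducible and $\rho(P)=p_S$. Let $u$ be a positive solution of $-\Delta u=F(u)$ in $\rn$.

(i) Every row of $P$ has sum $p_S$.

(ii) If the functions $F_i(u)/u_i$ are bounded in $\rn$, then $u_i(x)=c_iU((x-x_0)/\lambda)$ for some $c_i>0$, with $x_0\in\rn$ and $\lambda>0$ independent of $i$.
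\end{thm}

\begin{rmq}\rm
(a) The bound $p_S$ in Theorem \ref{thmliouv} is optimal for every irreducible coupling pattern. Let $P$ be irreducible with $\rho(P)\ge p_S$, and let $\xi$ be its Perron vector. The matrix $q_{ij}=p_{ij}\xi_j/\xi_i$ is diagonally similar to $P$, and all its rows have sum $\rho(P)$. So \eqref{model} has the solution $(w,\dots,w)$, where $w$ is a positive entire solution of $-\Delta w=w^{\rho(P)}$.

(b) For an individual matrix the criterion is sufficient but need not be necessary. For the Lane--Emden system it reads $pq<p_S^2$. This region is smaller than the optimal one of \cite{OAI}, and is tangent to it at $p=q=p_S$. We do not determine the exact critical surface of \eqref{model}.

(c) A bound on the degree alone is not enough. In $\mathbb R^5$, where $p_S=7/3$, the functions $u=(1+|x|^2)^{-1}$ and $v=u^2$ solve the quadratic system $-\Delta u=u(2u+8v)$, $-\Delta v=v(24v-4u)$.
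\end{rmq}

\subsection{Universal estimates and sign-changing nonlinearities}

Theorem \ref{thmliouv} has the following local form. It implies a Harnack inequality for each component, with a constant independent of the solution.

\begin{thm}\label{thmuniv}
Let $\Omega\ne\rn$ be a domain and $\rho(P)<p_S$. Assume that $F(x,\cdot)$ satisfies \eqref{H} for each $x\in\Omega$, and that $\log F_i$ is locally Lipschitz in $x$, with $|\nabla_x\log F_i|\le A/\dist(x,\partial\Omega)$. Then every positive solution of \eqref{syst} in $\Omega$ satisfies
$$\frac{|\nabla u_i|^2}{u_i^2}+\frac{F_i(x,u)}{u_i}\le\frac{C(n,P,A)}{\dist(x,\partial\Omega)^2},\qquad i=1,\dots,m.$$
\end{thm}

For estimates of this kind see \cite{PQS,Lu} in the scalar case, and \cite{LLW} for the Lane--Emden system.

If the same exponent is used for all the equations, then the nonlinearities may change sign.

\begin{thm}\label{thmsign}
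Let $1<\sigma<p_S$, and let $\mathcal D\subset(0,\infty)^m$ be convex in the variables $\log u_j$. Assume that $F\in C^1((0,\infty)^m;\mathbb R^m)$ satisfies
\begin{equation}\label{H2}
u_i\partial_iF_i+\sum_{j\ne i}u_j|\partial_jF_i|\le\sigma F_i\quad\mbox{in }\mathcal D,\qquad i=1,\dots,m.
\end{equation}
Then every solution $u:B_R\to\mathcal D$ of $-\Delta u=F(u)$ satisfies $|\nabla\log u_i(0)|\le C(n,m,\sigma)/R$. In particular, every solution $u:\rn\to\mathcal D$ is constant.
\end{thm}

For instance, \eqref{H2} holds with $\sigma=q+1$ for the symbiotic systems $F_i=u_i\sum_ja_{ij}u_j^q$, where $a_{ij}\ge0$ for $i\ne j$. The number of species and the coefficients $a_{ii}$ are arbitrary.

\medskip
Section 3 contains the two-point estimates and their integration. In Section 4 we prove Theorems \ref{thmineq}--\ref{thmuniv} and \ref{illus1}. Section 5 treats sign-changing nonlinearities, and Section 6 boundary value problems. An elementary inequality is left to the appendix.

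\section{Preliminary results. Differential inequalities for moduli of continuity}

Let $u>0$ satisfy $-\Delta u=f\ge0$ in $\rn$. Comparison with a paraboloid gives
\begin{equation}\label{lower}
u(x)\ge\frac1{2n}\min_{\overline B_1(x)}f ,
\end{equation}
and this only uses the equation in $\overline B_1(x)$. If also $|\nabla\log u|\le L$, then comparison with the fundamental solution outside $B_1(y)$ gives
\begin{equation}\label{fund}
u(y)\le e^L|x-y|^{n-2}u(x)\qquad\mbox{for }|x-y|\ge1 .
\end{equation}

We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and
$$E_T[\varphi](s)=-\varphi''(s)+T\varphi'(s)^2-(n-1)T^2\,\frac{\varphi'(s)}s .$$

\begin{lem}\label{lempoint}
Let $u>0$ be of class $C^2$ in an open set, $w=\log u$, $V=-\Delta u/u$, and $|\nabla w|\le L$. Let $\varphi\in C^2$ and $0<\eta\le1$. Suppose that
$$w(y)-w(x)-\varphi(|x-y|)-\eta\bigl(\langle x\rangle+\langle y\rangle\bigr)$$
has a local maximum at $(x,y)$, with $s=|x-y|>0$. If $V(y)\le e^{4\theta}V(x)$ and $T=\tanh\theta$, then $E_T[\varphi](s)\le C(n,L)\,\eta$.
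\end{lem}

\begin{proof}
Let $\nu=(y-x)/s$, $a=(1+T)/2$ and $b=(1-T)/2$. Then
$$a+b=1,\qquad a-b=a^2-b^2=T,\qquad a^2=e^{4\theta}b^2 .$$
Both $\nabla w(x)$ and $\nabla w(y)$ equal $\varphi'(s)\nu+O(\eta)$. Differentiating twice along $t\mapsto(x-ta\nu,\,y+tb\nu)$, we get
$$b^2w_{\nu\nu}(y)-a^2w_{\nu\nu}(x)\le\varphi''(s)+2\eta .$$
For a unit vector $\tau\perp\nu$, the path $t\mapsto(x+ta\tau,\,y+tb\tau)$ gives
$$b^2w_{\tau\tau}(y)-a^2w_{\tau\tau}(x)\le T^2\varphi'(s)/s+2\eta .$$
We sum over an orthonormal basis and use $-\Delta w=V+|\nabla w|^2$. This yields
$$E_T[\varphi](s)\le b^2V(y)-a^2V(x)+C\eta\le C\eta.\qedhere$$
\end{proof}

Let $u:\rn\to(0,\infty)^m$ be such that each $w_i=\log u_i$ is $L$-Lipschitz. We set
\begin{equation}\label{defomega}
\delta(x,y)=\max_i|w_i(y)-w_i(x)|,\qquad \omega_0(s)=\sup_{|x-y|=s}\delta(x,y).
\end{equation}
The function $\omega_0$ is $L$-Lipschitz and $\omega_0(0)=0$. We call its least concave majorant $\omega$ on $[0,\infty)$ the {\it concave modulus} of $\log u$. It is nondecreasing and $L$-Lipschitz, and $\omega(0)=0$. We say that $\varphi$ {\it touches} a function at $s>0$ if $\varphi$ is $C^2$ near $s$, lies above the function near $s$, and agrees with it at $s$.

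The next lemma is stated for sequences in view of Section 5. In Section 4 we take $u^k=u$.

\begin{lem}\label{lemvisc}
Let $u^k\in C^2(B_{R_k};(0,\infty)^m)$, with $R_k\to\infty$, satisfy $|\nabla\log u_i^k|\le L$ and converge locally uniformly to $u>0$. Let $w^k_i$, $V_i^k$, $\delta^k$ be the associated quantities. Assume that, for some continuous function $\Theta$,
\begin{equation}\label{twopt}
V_i^k(y)\le e^{4\Theta(|x-y|,\,\delta^k(x,y))}\,V_i^k(x)\quad\mbox{whenever}\quad w_i^k(y)-w_i^k(x)=\delta^k(x,y).
\end{equation}

(i) If $\varphi$ touches $\omega_0$ at $s$, then $E_T[\varphi](s)\le0$ with $T=\tanh\Theta(s,\omega_0(s))$.

(ii) If $\varphi$ touches $\omega$ at $s$ and $\varphi''(s)<0$, then $E_T[\varphi](s)\le0$ with $T=\tanh\Theta(s,\omega(s))$.
\end{lem}

\begin{proof}
(i) After adding $(\cdot-s)^4$ to $\varphi$, we have $\varphi>\omega_0$ on $J\setminus\{s\}$, for a compact interval $J\subset(0,\infty)$ centered at $s$. The function
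$$\delta(x,y)-\varphi(|x-y|)-\eta\bigl(\langle x\rangle+\langle y\rangle\bigr)$$
attains its maximum over $\{|x-y|\in J\}$, and this maximum tends to $0$ as $\eta\to0$. Hence $|x-y|\to s$ and $\delta(x,y)\to\omega_0(s)$ at the maximum points.

For small fixed $\eta$, these points form a compact subset of the interior of $\{|x-y|\in J\}$. So the same function with $\delta^k$ in place of $\delta$ has local maximum points $(x_k,y_k)$ which converge, along a subsequence, to one of them. By symmetry we may assume $\delta^k(x_k,y_k)=w_i^k(y_k)-w_i^k(x_k)$ for some $i$. We apply Lemma \ref{lempoint} to $u_i^k$, let $k\to\infty$, and then let $\eta\to0$.

(ii) The function $\omega$ is affine near any point where $\omega>\omega_0$, and a function touching it there has $\varphi''\ge0$. Thus $\omega(s)=\omega_0(s)$, and (i) applies.
\end{proof}

The following lemma is the core of the paper.

\begin{lem}\label{lemode}
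Let $\omega\not\equiv0$ be concave, nondecreasing and Lipschitz on $[0,\infty)$, with $\omega(0)=0$ and $\omega(s)=o(s)$ as $s\to\infty$. Let $\theta\in C([0,\infty))$ and $T(s)=\tanh\theta_+(s)$. Assume that $E_{T(s)}[\varphi](s)\le0$ whenever $\varphi$ touches $\omega$ at $s$ and $\varphi''(s)<0$.

(i) Then $\omega'$ is locally Lipschitz in $(0,\infty)$ and $0<\omega'(s)<(n-2)/s$. In particular $\omega'\in L^{n+1}(0,\infty)$.

(ii) If $\theta(s)=\int_0^s\theta'$ with $\theta'\in L^{n+1}(0,\infty)$, then
\begin{equation}\label{odeint}
\int_0^\infty(\omega')^{n+1}\le(n-2)\int_0^\infty(\omega')^n\,\theta' .
\end{equation}
Equality holds only if $\omega(s)=(n-2)\arsinh\frac{s}{2\lambda}$ for some $\lambda>0$.
\end{lem}

\begin{proof}
(i) Let $L$ be the Lipschitz constant of $\omega$. Every function touching $\omega$ at $s$ satisfies $\varphi''(s)\ge-(n-1)L/s$. Hence $\omega+(n-1)Ls^2/(2a)$ is convex on $(a,\infty)$ for each $a>0$, since otherwise it could be touched by a strictly concave parabola. As $\omega$ is concave, $\omega'$ is locally Lipschitz.

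At a point where $\omega''$ exists and is negative, we can touch $\omega$ by its second order Taylor polynomial plus $\eps(\cdot-s)^2$. Therefore
$$-\omega''\le\bigl[(n-1)T^2\omega'/s-T(\omega')^2\bigr]_+\qquad\mbox{a.e.}$$
In particular $s^{n-1}\omega'$ is nondecreasing. Since $\omega'>0$ near $0$, we get $\omega'>0$ everywhere. Set
$$z=\frac{s\,\omega'}{n-2},\qquad \kappa=-\frac{s\,\omega''}{\omega'} .$$
Then, almost everywhere,
\begin{equation}\label{zk}
sz'=z(1-\kappa),\qquad 0\le\kappa\le\bigl[(n-1)T^2-(n-2)zT\bigr]_+ .
\end{equation}

Suppose $z(s_0)\ge1$. The upper bound for $\kappa$ in \eqref{zk} is continuous, and is less than $1$ wherever $z\ge1$. So $z$ is strictly increasing on $[s_0,\infty)$, and $z\ge1+\eps$ for large $s$, with some $\eps\in(0,1)$. Then \eqref{zk} gives $\kappa\le1-\eps$ for large $s$, whence $z\to\infty$. But $\kappa=0$ wherever $z\ge2$. Thus $\omega'$ is eventually a positive constant, which contradicts $\omega=o(s)$. Hence $z<1$.

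\smallskip
(ii) Let $\zeta=\artanh z$ and $B=(\omega')^n(\theta-\zeta)$. By \eqref{zk},
$$B'=(\omega')^n\theta'-\frac{(\omega')^n}{s}\Bigl[n\kappa(\theta-\zeta)+\frac{z(1-\kappa)}{1-z^2}\Bigr].$$
Since $(\omega')^nz/s=(\omega')^{n+1}/(n-2)$, this can be written as
\begin{equation}\label{ident}
(\omega')^n\theta'-\frac{(\omega')^{n+1}}{n-2}=B'+\frac{(\omega')^n}{s}\,D,\qquad D:=n\kappa(\theta-\zeta)-z\,\frac{\kappa-z^2}{1-z^2}.
\end{equation}
By \eqref{zk} and Lemma \ref{lemalg} in the appendix, $D\ge0$ a.e., and $D=0$ only where $\kappa=z^2$.

Clearly $B(s)\to0$ as $s\to0$. We claim that $\limsup_{s\to\infty}B(s)\ge0$. For this we may assume $\theta<\zeta$ for all large $s$. Then $T<z$, so $\kappa\le T^2$ by \eqref{zk}, and
$$sz'\ge z(1-T^2)\ge z\,e^{-2\theta_+}.$$
H\"older's inequality gives $|\theta(s)|\le Cs$ for $s\ge1$. Hence, for large $s$,
$$1-z(s)\ge z(2s)-z(s)\ge c\,e^{-Cs}.$$
So $\zeta\le Cs$ and $|B|\le Cs^{1-n}$, which proves the claim.

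Integrating \eqref{ident} now yields \eqref{odeint}. In case of equality, $D=0$ a.e., so $sz'=z(1-z^2)$. Thus $z=s/\sqrt{s^2+4\lambda^2}$ for some $\lambda>0$, and the formula for $\omega$ follows.
\end{proof}

\section{Proofs of the inequality and of the Liouville and classification theorems}

\subsection{Proof of Theorem \ref{thmineq}}

We prove a more precise statement.

\begin{propo}\label{propkey}
Let $u\in C^2(\rn)$, $u>0$, $f=-\Delta u>0$ and $|\nabla\log u|\le L$. Let $\omega$ be the concave modulus of $\log u$. If $0\le g\in L^{n+1}(0,\infty)$ and $|\log f(x)-\log f(y)|\le\int_0^{|x-y|}g$ for all $x,y$, then
\begin{equation}\label{keylin}
p_S\int_0^\infty(\omega')^{n+1}\le\int_0^\infty(\omega')^ng<\infty .
\end{equation}
Equality holds only if $\omega(s)=(n-2)\arsinh\frac{s}{2\lambda}$ for some $\lambda>0$.
\end{propo}

\begin{proof}
Since $f>0$, we have $\omega\not\equiv0$. By \eqref{fund},
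\begin{equation}\label{loggrowth}
\omega(s)\le L+(n-2)\log(1+s).
\end{equation}
Let $G(s)=\int_0^sg$, $w=\log u$ and $V=f/u$. If $w(y)-w(x)=t$, then $V(y)\le e^{G(|x-y|)-t}\,V(x)$. As $V>0$, condition \eqref{twopt} holds with $m=1$ and $4\Theta(s,t)=(G(s)-t)_+$. By Lemma \ref{lemvisc}(ii), we can apply Lemma \ref{lemode} with $4\theta=G-\omega$. We get
$$\frac4{n-2}\int_0^\infty(\omega')^{n+1}\le\int_0^\infty(\omega')^n(g-\omega'),$$
which is \eqref{keylin}, together with the statement on equality.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{thmineq}}]
Let $f=-\Delta u$. We may assume $[\log f]<\infty$. Then $\log f$ is uniformly continuous, so $f/u$ is bounded, by \eqref{lower}. The Harnack inequality and the gradient estimate for linear equations show that $\nabla\log u$ is bounded. For any $g$ allowed in the definition of $[\log f]$, Proposition \ref{propkey} and H\"older's inequality give
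$$p_S[\log u]\le p_S\|\omega'\|_{n+1}\le\|g\|_{n+1}.$$
This proves \eqref{key}. Finally, $-\Delta U=n(n-2)U^{p_S}$ and $|\log U(x)-\log U(y)|\le(n-2)\log(1+|x-y|)$, which gives the last assertion.
\end{proof}

\subsection{Proofs of Theorems \ref{thmliouv} and \ref{thmuniv}}

We call $u\in C^2(\rn;(0,\infty)^m)$ {\it admissible} if each $\nabla\log u_i$ is bounded and the functions $f_i=-\Delta u_i$ satisfy
\begin{equation}\label{adm}
0\le f_i(x)\le f_i(y)\exp\Bigl(\sum_jp_{ij}\Bigl|\log\frac{u_j(x)}{u_j(y)}\Bigr|\Bigr),\qquad x,y\in\rn .
\end{equation}
For each $i$, either $f_i\equiv0$ and $u_i$ is constant, or $f_i>0$ and $\log f_i$ is Lipschitz. In both cases $f_i/u_i$ is bounded, by \eqref{lower}.

Let $\omega_i$ be the concave modulus of $\log u_i$, and $N_i=\|\omega_i'\|_{n+1}$. This number is finite, by \eqref{loggrowth} and $\omega_i'(s)\le\omega_i(s)/s$. If $u_i$ is not constant, Proposition \ref{propkey} with $g=\sum_jp_{ij}\omega_j'$ gives
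\begin{equation}\label{chain}
p_SN_i^{n+1}\le\sum_jp_{ij}\int_0^\infty(\omega_i')^n\omega_j'\le N_i^n\sum_jp_{ij}N_j .
\end{equation}
If $u_i$ is constant, then $N_i=0$. Hence the vector $N$ satisfies
\begin{equation}\label{PN}
p_SN\le PN .
\end{equation}
By iteration, $0\le N\le(P/p_S)^kN$ for all $k$. This proves the following.

\begin{propo}\label{propadm}
If $\rho(P)<p_S$, every admissible function is constant.
\end{propo}

To reduce general solutions to admissible ones we use a doubling argument, as in \cite{PQS}. Let $M\ge0$ be continuous in $\overline B_r(\bar x)$, with $M(\bar x)>0$. Let $x^*$ maximize $(r-|x-\bar x|)M(x)$, and put $r^*=(r-|x^*-\bar x|)/2$. Then
\begin{equation}\label{doubling}
r^*M(x^*)\ge rM(\bar x)/2,\qquad M\le2M(x^*)\ \mbox{ in }B_{r^*}(x^*)\subset B_r(\bar x).
\end{equation}
We normalize each component separately, so that semitrivial limits cannot occur.

\begin{lem}\label{lemresc}
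Let $u^k>0$ solve $-\Delta u^k=F^k(x,u^k)$ in $\overline B_{r_k}(\bar x_k)$, where $F^k(x,\cdot)$ satisfies \eqref{H} and $|\nabla_x\log F_i^k|\le A/r_k$. Set
$$M_k=\sum_i\Bigl(|\nabla\log u_i^k|+(-\Delta u_i^k/u_i^k)^{1/2}\Bigr),$$
and assume $r_kM_k(\bar x_k)\to\infty$. Then there are $x_k$ and $\lambda_k>0$ such that a subsequence of
\begin{equation}\label{resc}
v_i^k(x)=u_i^k(x_k+\lambda_kx)/u_i^k(x_k)
\end{equation}
converges in $C^2_{loc}(\rn)$ to a nonconstant admissible function.
\end{lem}

\begin{proof}
Take $x_k=x_k^*$ from \eqref{doubling} and $\lambda_k=1/M_k(x_k)$. The quantity $M$ associated with $v^k$ equals $1$ at the origin, and is at most $2$ on balls whose radii tend to infinity. On these balls, $v^k$ satisfies \eqref{adm} up to the factor $\exp(A\lambda_k|x-y|/r_k)$, and $\lambda_k/r_k\to0$. Hence the functions $\log v_i^k$ and $\Delta v_i^k$ are locally bounded and locally Lipschitz, uniformly in $k$. By Schauder estimates, a subsequence converges in $C^2_{loc}$. The limit is admissible and has $M(0)=1$.
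\end{proof}

\begin{proof}[\underline{Proof of Theorems \ref{thmliouv} and \ref{thmuniv}}]
If $u$ is a positive entire solution, Lemma \ref{lemresc} applies with $u^k=u$, $\bar x_k=0$, $r_k=k$ and $A=0$. If Theorem \ref{thmuniv} fails, the lemma applies to a sequence of counterexamples, with $r_k=\frac12\dist(\bar x_k,\partial\Omega_k)$. In both cases we contradict Proposition \ref{propadm}.
\end{proof}

\subsection{Proofs of Theorems \ref{thmcrit} and \ref{illus1}}

\begin{propo}\label{propcrit}
Let $P$ be irreducible with $\rho(P)=p_S$, and let $u$ be admissible and nonconstant. Then every row of $P$ has sum $p_S$, and $u_i=c_iU((\cdot-x_0)/\lambda)$ for some $c_i$, $x_0$, $\lambda$.
\end{propo}

\begin{proof}
{\it Step 1: Identification of the moduli.} Multiplying \eqref{PN} by the positive left Perron vector of $P$, we get $PN=p_SN$. Since $N\ne0$ and $P$ is irreducible, all $N_i$ are positive. So both inequalities in \eqref{chain} are equalities. The first gives $\omega_i(s)=(n-2)\arsinh\frac{s}{2\lambda_i}$. The second shows that $\omega_i'$ and $\omega_j'$ are proportional if $p_{ij}>0$, that is, $\lambda_i=\lambda_j$. Thus all the $\omega_i$ coincide, and $PN=p_SN$ says that the rows of $P$ have sum $p_S$. After a dilation,
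$$\omega_i(s)=\omega(s):=(n-2)\arsinh(s/2)\qquad\mbox{for all }i.$$

For $0<|x|\le\lambda$, put
$$x^\lambda=\frac{\lambda^2x}{|x|^2},\qquad \ell_\lambda(x)=(n-2)\log\frac\lambda{|x|},\qquad \KK_\lambda v(x)=e^{\ell_\lambda(x)}v(x^\lambda).$$
The Kelvin transform satisfies $\Delta\KK_\lambda v(x)=e^{p_S\ell_\lambda(x)}(\Delta v)(x^\lambda)$. Hence, for any admissible $v$,
\begin{equation}\label{kelvin}
-\Delta\KK_\lambda v_i(x)\ge-\Delta v_i(x)\,\exp\Bigl(\sum_jp_{ij}\Bigl\{\ell_\lambda(x)-\Bigl|\log\frac{v_j(x)}{v_j(x^\lambda)}\Bigr|\Bigr\}\Bigr).
\end{equation}
Note also that $\omega(|x-x^1|)=\ell_1(x)$.

\smallskip
{\it Step 2: Suitable translates converge to $U$.} Since $\omega$ is strictly concave, it coincides with the function $\omega_0$ of \eqref{defomega} for each component. So there are points with $|x_k-y_k|=3/2$ and
$$\log\frac{u_1(y_k)}{u_1(x_k)}\to\omega(3/2)=(n-2)\log2 .$$
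Let $\xi_k=y_k+(y_k-x_k)/3$ and $u_i^k=u_i(\xi_k+\cdot)/u_i(\xi_k)$. Along a subsequence, $u^k$ converges in $C^2_{loc}$ to an admissible $v$, and $|\log v_j(x)-\log v_j(y)|\le\omega(|x-y|)$ for all $j$. Thus the expressions in braces in \eqref{kelvin} are nonnegative for $\lambda=1$. So each $\KK_1v_i-v_i$ is nonnegative and superharmonic in $B_1\setminus\{0\}$.

We have $|y_k-\xi_k|=1/2$ and $x_k-\xi_k=4(y_k-\xi_k)$. Therefore $\KK_1v_1-v_1$ vanishes at a point of $\partial B_{1/2}$, and so it vanishes identically.

Suppose $\KK_1v_i\equiv v_i$ and $p_{ij}>0$. Then $v_i$ is nonconstant, so $-\Delta v_i>0$, and \eqref{kelvin} forces $\log(v_j(x)/v_j(x^1))=\pm\ell_1(x)$. By connectedness the sign is the same throughout $B_1\setminus\{0\}$. The minus sign would make the superharmonic function $v_j$ tend to infinity at infinity, which is impossible. So $\KK_1v_j\equiv v_j$, and by irreducibility this holds for all $j$.

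Consequently, for $0<|x|<1$, the function $y\mapsto\log v_j(y)-\omega(|y-x^1|)$ has a maximum at $y=x$. This gives
$$\nabla\log v_j(x)=-\omega'\bigl(|x|^{-1}-|x|\bigr)\frac x{|x|}=-\frac{(n-2)x}{1+|x|^2}.$$
Hence $v_j=U$ in $B_1$, and in $\rn$ by Kelvin invariance.

\smallskip
{\it Step 3: The sequence $\xi_k$ is bounded.} We first claim that, for large $k$,
\begin{equation}\label{oneside}
\log\frac{u_j^k(x^\lambda)}{u_j^k(x)}\le\ell_\lambda(x)\qquad\mbox{for all $j$, }\ 1\le\lambda\le2,\ \ 0<|x|\le\lambda .
\end{equation}
Let $R>2$ and $X=x^\lambda$. If $|X|>R$, we apply \eqref{fund} to the points $X$ and $-RX/|X|$. For large $k$ this gives $u_j^k(X)\le CR^{2-n}|X|^{n-2}$, with $C$ independent of $R$ and $k$. Since $u_j^k\ge c(n)>0$ in $\overline B_2$ and $e^{\ell_\lambda(x)}\ge(|X|/2)^{n-2}$, we obtain \eqref{oneside} by fixing $R$ large. If $|X|\le R$, then $|x|\ge1/R$. For large $k$, $u_j^k$ decreases along rays in $\{1/R\le|x|\le R\}$, so the left side of \eqref{oneside} is nonpositive. The claim is proved.

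We now move spheres, as in \cite{LZ}. Since $\KK_2U<U$ on $\partial B_1$, we can fix $k$ such that \eqref{oneside} holds and $\KK_2u_1^k<u_1^k$ on $\partial B_1$. Consider the set of $\lambda\in[1,2]$ such that
\begin{equation}\label{ms}
\KK_\lambda u_j^k\ge u_j^k\quad\mbox{in }B_\lambda\setminus\{0\},\quad\mbox{for all }j.
\end{equation}
It is closed and contains $1$ but not $2$. Let $\Lambda$ be its maximum. By \eqref{oneside}, \eqref{ms} and \eqref{kelvin}, each $z_j=\KK_\Lambda u_j^k-u_j^k$ is nonnegative and superharmonic in $B_\Lambda\setminus\{0\}$.

Suppose that no $z_j$ vanishes identically. Then each $z_j$ is positive, and bounded away from zero near the origin. Hopf's lemma gives $\partial_r(r^{(n-2)/2}u_j^k)>0$ near $\partial B_\Lambda$. It follows that \eqref{ms} holds for $\lambda$ slightly larger than $\Lambda$. Indeed, near $\partial B_\Lambda$ this is a consequence of the last inequality. Near the origin it follows from
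$$\KK_\lambda u_j^k(x)=(\Lambda/\lambda)^{n-2}\,\KK_\Lambda u_j^k(\Lambda^2x/\lambda^2),$$
and in between it holds by continuity. This contradicts the choice of $\Lambda$.

So $u_j^k=\KK_\Lambda u_j^k$ for some $j$, and therefore $\nabla\log u_j\to0$ at infinity. On the other hand, $|\nabla\log u_j(\xi_l+e_1)|\to(n-2)/2$ as $l\to\infty$, by Step 2. Hence $\xi_l$ is bounded. If $x_0$ is a limit point, Step 2 gives $u_i=u_i(x_0)U(\cdot-x_0)$ for all $i$.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{thmcrit}}]
Lemma \ref{lemresc} provides a nonconstant admissible function, so (i) follows from Proposition \ref{propcrit}. In case (ii), $u$ itself is admissible, by the linear Harnack and gradient estimates.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{illus1}}]
Part (i) is Theorem \ref{thmliouv} with $P=|Q|$. For (ii), suppose that \eqref{model} has a positive solution. The limit $v$ given by Lemma \ref{lemresc} solves $-\Delta v_i=c_i\prod_jv_j^{q_{ij}}$ for some constants $c_i\ge0$. By Proposition \ref{propcrit}, $\sum_j|q_{ij}|=p_S$, and all $v_i$ are multiples of one function $U((\cdot-x_0)/\lambda)$. The equations for $v$ then give $\sum_jq_{ij}=p_S$. Hence $Q=|Q|$.

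Conversely, let $Q$ be nonnegative and irreducible, with row sums $p_S$. Then $u_i=(n(n-2))^{(n-2)/4}U$ is a solution. For such $Q$, a theorem of Chipot, Shafrir and Wolansky states that all components of any positive entire solution of \eqref{model} are multiples of one function $U((\cdot-x_0)/\lambda)$; see \cite{CSW} and \cite[Theorem 1.1]{GZ}.
\end{proof}

\section{Systems with reaction and absorption terms}

\begin{proof}[\underline{Proof of Theorem \ref{thmsign}}]
Put $\gamma=\sigma-1$, so that $0<\gamma<4/(n-2)$. In terms of $V_i=F_i/u_i$, condition \eqref{H2} reads
$$u_i\partial_iV_i+\sum_{j\ne i}u_j|\partial_jV_i|\le\gamma V_i .$$
Let $w_i(y)-w_i(x)=\delta(x,y)=\delta$. Along the segment from $\log u(x)$ to $\log u(y)$, parametrized by $t\in[0,1]$, we have $dV_i/dt\le\gamma\delta V_i$. Hence $V_i(y)\le e^{\gamma\delta}V_i(x)$, whatever the sign of $V_i$. This is \eqref{twopt} with $\Theta(s,t)=\gamma t/4$, and it is preserved by the rescaling \eqref{resc}.

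Suppose that the estimate fails. We apply \eqref{doubling} to $M=\max_i|\nabla\log u_i|$ and rescale. This gives functions $u^k$ on balls $B_{R_k}$, $R_k\to\infty$, which satisfy \eqref{twopt} and
$$u_i^k(0)=1,\qquad |\nabla w_i^k|\le2,\qquad \max_i|\nabla w_i^k(0)|=1 .$$
A subsequence converges locally uniformly to some $u>0$. Let $\omega_0$ and $\omega$ be as in \eqref{defomega}.

\smallskip
{\it Step 1: The limit is constant.} We first show that $\omega_0(s)=o(s)$. Otherwise, take $0<\beta<\limsup_{s\to\infty}\omega_0(s)/s$, and let $s_\eps$ maximize $\omega_0(s)-\beta s-\eps s^2$. As $\eps\to0$ the maximum tends to infinity, and so do $s_\eps$ and $\omega_0(s_\eps)$. Since $\omega_0$ is $2$-Lipschitz, $\beta+2\eps s_\eps\le2$. Lemma \ref{lemvisc}(i) gives
$$-2\eps+\beta^2\tanh\bigl(\gamma\omega_0(s_\eps)/4\bigr)-2(n-1)/s_\eps\le0,$$
which is false for small $\eps$.

Hence $\omega(s)=o(s)$ as well. If $\omega\not\equiv0$, Lemma \ref{lemode} applies with $\theta=\gamma\omega/4$, and \eqref{odeint} gives $\gamma\ge4/(n-2)$, a contradiction. So $\delta^k\to0$ locally uniformly.

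\smallskip
{\it Step 2: Conclusion.} Let $\varphi(s)=s/2-s^2/8$ and fix a small $\eta>0$. On $\overline B_1\times\overline B_1$ consider
$$\delta^k(x,y)-\varphi(|x-y|)-\eta\bigl(\langle x\rangle+\langle y\rangle-2\bigr).$$
Its maximum is positive, because $\max_i|\nabla w_i^k(0)|=1>\varphi'(0)$. So it is attained at a pair with $s=|x-y|>0$. For large $k$ this pair is interior, since $\delta^k\to0$. Lemma \ref{lempoint} gives
$$\frac14\le\frac{(n-1)T^2}{2s}+C\eta,\qquad T=\tanh\bigl(\gamma\delta^k(x,y)/4\bigr).$$
As $\delta^k\le2s$, we have $T^2/s\le\gamma^2\delta^k/8\to0$. This is a contradiction if $\eta$ is small.
\end{proof}

\begin{proof}[\underline{Proof of Corollary \ref{cormss}}]
We first confine the solution to a sector, by adapting the argument of \cite{MSS}. We use two results on continuous $H^1_{loc}$ solutions in $\rn$, namely \cite[Lemmas 3.2 and 3.4]{MSS}; the second goes back to F.-H. Lin.
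\begin{itemize}
\item[(a)] If $0\le t\le n/(n-2)$, $V\ge0$ is continuous and $\liminf_{R\to\infty}R^{-n}\int_{B_R\setminus B_{R/2}}V>0$, then $-\Delta Z\ge VZ^t$ has no positive solution.
\item[(b)] If $t>1$, $A>0$, $W\ge0$ and $\Delta W\ge A(1+|x|^2)^{-1}W^t$, then $W\equiv0$.
\end{itemize}
Let $(u,v)$ be a positive solution, let $f,g$ be the right sides in \eqref{mss}, and let $\sigma=p+q+r$. Set $K_1=(d/b)^{1/q}$ and $K_2=(a/c)^{1/q}\in(K_1,\infty]$, and fix $K\in(K_1,K_2)$. For some $\eps>0$, we have $f\ge\eps u^rv^{p+q}$ where $u\le Kv$, and $g\ge\eps v^ru^{p+q}$ where $u\ge Kv$. By Kato's inequality, $Z=\min(u,Kv)$ satisfies
\begin{equation}\label{Z}
-\Delta Z\ge\eps'\max(u,Kv)^{p+q}Z^r\ge\eps'Z^\sigma
\end{equation}
for some $\eps'>0$. In particular $\sigma>1$, by (a).

We claim that $u\le K_2v$. We may assume $c>0$. Where $u>K_2v$ we have $f<0<g$, so $W=(u-K_2v)_+$ is subharmonic. Suppose $W\not\equiv0$.

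Let first $r<n/(n-2)$. The maximum of $W$ on $\partial B_{3R/4}$ stays away from zero as $R\to\infty$. The local maximum principle for subharmonic functions holds with any positive exponent \cite[Theorem 9.20]{GT}. Hence $V=W^{p+q}$ satisfies the condition in (a). Since $W\le u$, this contradicts \eqref{Z}.

Let now $r\ge n/(n-2)$. Then $p<2/(n-2)$. Since $Z$ is positive and superharmonic, $Z^p\ge c_1(1+|x|^2)^{-1}$ for some $c_1>0$. On $\{W>0\}$,
$$K_2g-f\ge cu^rv^p\bigl(u^q-(K_2v)^q\bigr)\ge c\min(1,q)\,v^pu^{r+q-1}W\ge c_2Z^pW^{r+q}.$$
Kato's inequality and (b) give a contradiction.

The claim is proved, and by symmetry $u\ge K_1v$. So the solution takes its values in $\mathcal D=\{K_1v\le u\le K_2v\}$, where $f,g\ge0$. In $\mathcal D$ we have $\partial_vf=pf/v+aqu^rv^{p+q-1}\ge0$, and likewise $\partial_ug\ge0$. Thus \eqref{H2} holds by Euler's identity. By Theorem \ref{thmsign} the solution is constant, which contradicts \eqref{Z}.
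\end{proof}

\section{A priori estimates and existence in bounded domains}

We follow the rescaling method of \cite{GS1}, applied to the gradient of $\log(u_i/\psi)$ rather than to the size of $u$. For case (D) we need a result in the half-space $H=\{x_n>0\}$.

\begin{lem}\label{lemhalf}
Let $q_{ij},b_i,c_i\ge0$ and $\rho(Q)<p_S$. Let $u_i=x_ne^{h_i}\in C^2(\overline H)$, with $|\nabla h_i|\le1$, solve
\begin{equation}\label{half}
-\Delta u_i=f_i:=c_i\,x_n^{b_i}\prod_ju_j^{q_{ij}}\quad\mbox{in }H.
\end{equation}
Then each $h_i$ is constant.
\end{lem}

\begin{proof}
{\it Step 1: Monotonicity in $x_n$.} We use moving planes. Let $\Lambda$ be the supremum of the numbers $\lambda_0$ such that
\begin{equation}\label{mp}
u_i(x',x_n)\le u_i(x',2\lambda-x_n)\qquad\mbox{for all $i$ and }0<x_n<\lambda\le\lambda_0 .
\end{equation}
Since $\partial_n\log u_i\ge1/x_n-1$, we have $\Lambda\ge1/2$. Suppose $\Lambda<\infty$. Then the inequality in \eqref{mp} fails for a fixed $i$, some $\lambda_k\downarrow\Lambda$, and points $(x_k',t_k)$ with $t_k\to t\in[0,\Lambda]$.

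Translate by $(x_k',0)$ and multiply each component by a constant, so that $h(0)=0$. The new constants $c_j$ are bounded, by \eqref{lower} at the point $2e_n$. By Schauder estimates, a subsequence converges in $C^2_{loc}(\overline H)$ to a positive solution $v$ of a system of the form \eqref{half}, which satisfies \eqref{mp} with $\lambda_0=\Lambda$.

The function $z=v_i(x',2\Lambda-x_n)-v_i(x)$ is nonnegative and superharmonic in $\{0<x_n<\Lambda\}$, and is positive on $\{x_n=0\}$. Hence $z>0$ for $0\le x_n<\Lambda$, and $\partial_nv_i(0,\Lambda)>0$ by Hopf's lemma. But by construction $z(0,t)\le0$ if $t<\Lambda$, and $\partial_nv_i(0,\Lambda)\le0$ if $t=\Lambda$. So $\Lambda=\infty$, and all $u_i$ and $f_i$ are nondecreasing in $x_n$.

\smallskip
{\it Step 2: All $c_i$ vanish.} If $c_j=0$, then $u_j$ is a positive harmonic function vanishing on $\partial H$, hence a multiple of $x_n$. Suppose that some $c_i$ is positive. The components with $c_i>0$ solve a system of the form \eqref{half} whose matrix is a principal submatrix of $Q$. Its spectral radius is less than $p_S$, so Theorem \ref{thmuniv} applies in $H$.

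For $R>2$ we get $u_i(Re_n)\ge cR^2f_i(Re_n)\ge cR^2f_i(e_n)$, and then $u_i\ge cR^2$ in $B_{R/2}(Re_n)$. By the maximum principle,
$$u_i(x)\ge cR^2\bigl(R^{n-2}|x-Re_n|^{2-n}-1\bigr)\qquad\mbox{for }R/2\le|x-Re_n|\le R .$$
Thus $u_i(e_n)\ge cR$, with $c>0$ independent of $R$. This is absurd.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{illus2}}]
Let $s_i=\sum_jq_{ij}$, and fix $\gamma\in(0,1)$ such that $a_i,\mu_i,\psi^{s_i}\in C^\gamma(\overline\Omega)$. In case (D), division by $\psi$ maps the functions in $C^{2,\gamma}(\overline\Omega)$ which vanish on $\partial\Omega$ boundedly into $C^{1,\gamma}(\overline\Omega)$. For $t\in[0,1]$ and arbitrary constants $c_i>0$, consider
\begin{equation}\label{homot}
-\Delta u_i-\mu_iu_i=c_i\,a_i\,\psi^{s_i}e^{t(Qh)_i},\qquad u_i=\psi e^{h_i},\quad h\in C^1(\overline\Omega)^m,
\end{equation}
with the given boundary condition. By elliptic regularity and Hopf's lemma, the positive solutions of \eqref{bvp} are exactly the solutions of \eqref{homot} with $t=c_i=1$.

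\smallskip
{\it Step 1: We have $|\nabla h|\le C$, with $C$ independent of $t$ and $c_i$.} Otherwise there are solutions with $t_k\to t$ and
$$\lambda_k^{-1}:=\max_i\max_{\overline\Omega}|\nabla h_i^k|\to\infty .$$
Let the maximum be attained at $x_k$. On $\Omega_k=(\Omega-x_k)/\lambda_k$ set
$$\tilde h^k=h^k(x_k+\lambda_k\cdot)-h^k(x_k),\qquad \tilde\psi_k=\frac{\psi(x_k+\lambda_k\cdot)}{\psi(x_k)+\lambda_k},\qquad \tilde u_i^k=\tilde\psi_k\,e^{\tilde h_i^k}.$$
Along a subsequence, $\Omega_k$ converges to $\rn$ or to a half-space. The functions $\tilde\psi_k$ converge locally smoothly to some $\psi_\infty$. If the limit domain is a half-space and we are in case (D), then $\psi_\infty$ is a positive multiple of the distance to its boundary. Otherwise $\psi_\infty\equiv1$.

The functions $\tilde u^k$ solve a system of the form \eqref{homot}, with linear coefficients of size $O(\lambda_k^2)$ and new constants $\tilde c_i^k$. These constants are bounded, as one sees by testing the equations with a fixed cutoff function supported inside the limit domain. By Schauder estimates up to the boundary, $\tilde u^k$ is locally bounded in $C^{2,\gamma}$, and so $\tilde h^k$ is locally bounded in $C^{1,\gamma}$. In the limit we obtain $u_i=\psi_\infty e^{h_i}$, where $|\nabla h_i|\le1$, $\max_i|\nabla h_i(0)|=1$, and
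$$-\Delta u_i=c_i\,\psi_\infty^{(1-t)s_i}\prod_ju_j^{tq_{ij}},\qquad c_i\ge0 .$$
If the limit domain is $\rn$, then $u$ is admissible for $P=|Q|$, which contradicts Proposition~\ref{propadm}. The same applies to a half-space in case (N), after even reflection. For a half-space in case (D) we contradict Lemma \ref{lemhalf}, applied to the matrix $tQ$.

\smallskip
{\it Step 2: A priori bounds.} Let $\mathcal G_i$ be the inverse of $-\Delta-\mu_i$ with the given boundary condition. Since $\mu_i<\lambda_1$, this operator is well defined, and the strong maximum principle and Hopf's lemma hold. Fix $x_0\in\Omega$. For a positive solution of \eqref{bvp},
$$\psi(x_0)e^{h_i(x_0)}=e^{(Qh(x_0))_i}\;\mathcal G_i\bigl[a_i\psi^{s_i}e^{(Q(h-h(x_0)))_i}\bigr](x_0).$$
By Step 1, $h-h(x_0)$ is uniformly bounded. Hence so is $(I-Q)h(x_0)$. As $I-Q$ is invertible, $|h|\le C$, which is the desired bound.

\smallskip
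{\it Step 3: Existence.} Let $X=\{h\in C^1(\overline\Omega)^m:h(x_0)=0\}$. Define $\mathcal T:X\to X$ by
$$\mathcal T(h)_i=\log\frac{c_i\,\mathcal G_i\bigl[a_i\psi^{s_i}e^{(Qh)_i}\bigr]}\psi,$$
where $c_i=c_i(h)>0$ is chosen so that $\mathcal T(h)_i(x_0)=0$. This map is continuous and compact. If $g=t\,\mathcal T(g)$ with $t\in[0,1]$, then $h=\mathcal T(g)$ solves \eqref{homot}, so $g=th$ is bounded in $X$ by Step 1. The Leray--Schauder theorem \cite[Theorem 11.3]{GT} gives a fixed point of $\mathcal T$, that is, a solution $u$ of \eqref{homot} with $t=1$ and some $c_i>0$. Let $\beta\in\mathbb R^m$ solve $((I-Q)\beta)_i=-\log c_i$. Then the functions $e^{\beta_i}u_i$ solve \eqref{bvp}.
\end{proof}

\section{Appendix. An elementary inequality}

\begin{lem}\label{lemalg}
Let $0<z<1$, $\theta\in\mathbb R$, $T=\tanh\theta_+$ and $0\le\kappa\le[(n-1)T^2-(n-2)zT]_+$. Then
$$D=n\kappa(\theta-\artanh z)-z\,\frac{\kappa-z^2}{1-z^2}\ge0,$$
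and $D=0$ only if $\kappa=z^2$.
\end{lem}

\begin{proof}
If $\kappa=0$, then $D=z^3/(1-z^2)>0$. If $\kappa>0$, then $T>0$, so $\theta=\artanh T$. By continuity there is $S\in(0,T]$ with $\kappa=(n-1)S^2-(n-2)zS$. Since $\artanh$ is increasing and convex on $[0,1)$,
$$\theta-\artanh z\ge\artanh S-\artanh z\ge\frac{S-z}{1-z^2}.$$
Direct expansion gives
$$\kappa-z^2=(S-z)\bigl((n-1)S+z\bigr),\qquad n\kappa-z\bigl((n-1)S+z\bigr)=(S-z)\bigl(n(n-1)S+z\bigr).$$
Therefore
$$D\ge\frac{(S-z)^2\bigl(n(n-1)S+z\bigr)}{1-z^2}\ge0 .$$
If $D=0$, then $S=z$, and so $\kappa=z^2$.
\end{proof}

\end{document}
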